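```latex
\documentclass[11pt]{amsart}
\usepackage{mathpazo,fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Aut}{Aut}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

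\begin{document}
\title{Chern-Simons perturbation theory and the skein algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Feynman diagram expansion of $SL_2(\C)$ Chern-Simons theory, to all loop orders and up to a framing factor, at every irreducible acyclic flat connection on every closed oriented three-manifold. Along a surface the theory reduces to topological quantum mechanics. Varying the background produces a Fedosov connection on the character variety, and Wilson loops map the Kauffman bracket skein algebra to its flat sections. It follows that the Axelrod-Singer series is a pairing of two handlebody states, defined by the Kauffman bracket alone. Thus the Lagrangian and Hamiltonian quantizations agree as formal power series. On Seifert manifolds a localization argument sums the series. For Brieskorn spheres the result matches the asymptotics of the Reshetikhin-Turaev invariant at each irreducible connection.
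\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chern-Simons theory can be quantized in two ways \cite{Witten}. In the Lagrangian approach one expands the path integral around a flat connection $\rho$ on a closed three-manifold $M$. For acyclic $\rho$, the Feynman diagrams were turned into convergent integrals over configuration spaces by Axelrod and Singer \cite{AS} and Kontsevich \cite{Kontsevich}, and later by Bott and Cattaneo \cite{BC}. Their sum is a topological invariant
\[
Z(M,\rho)\in 1+\hbar\,\C[[\hbar]].
\]

In the Hamiltonian approach one cuts $M$ along a surface, quantizes the moduli space of flat connections on that surface, and pairs the states of the two halves. For $SL_2$ the quantized functions form the Kauffman bracket skein algebra \cite{BFK}. At roots of unity this approach leads to the Reshetikhin-Turaev invariants $Z_r(M)$ \cite{RT}. Witten predicted that the two answers agree:
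\begin{equation}\label{witten}
Z_r(M)\sim\sum_\rho e^{2\pi i r\,CS(\rho)}\cdot(\text{one-loop factor})\cdot Z(M,\rho),\qquad \hbar\propto 1/r .
\end{equation}
This prediction has an analytic half, which says that $Z_r(M)$ is governed by the formal semi-classical expansion of the Hamiltonian theory. It also has a perturbative half, which says that this formal expansion consists of the Feynman integrals. Our subject is the perturbative half.

For links in $\R^3$ and the trivial connection, the comparison is understood up to a renormalization of $\hbar$, by work of Poirier and Lescop \cite{Lescop-uniq}. Costello, Francis and Gwilliam \cite{CFG} have recently approached it through factorization algebras. Much less is known at nontrivial connections. Dimofte, Gukov, Lenells and Zagier \cite{DGLZ} compute series by quantizing character varieties, and argue on physical grounds that these are the Feynman series. Kitano and Shimizu \cite{KS} give a gluing formula at two loops. Cattaneo, Mnev and Reshetikhin \cite{CMR} set up a general gluing formalism for Batalin-Vilkovisky (BV) theories, and Moshayedi \cite{Moshayedi} proposes a conjectural route from it to Reshetikhin-Turaev theory. To our knowledge, $Z(M,\rho)$ has not been evaluated to all orders for any irreducible $\rho$.

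In one dimension the corresponding comparison is a theorem. Grady, Li and Li \cite{GLL} showed that BV quantization of topological quantum mechanics reproduces Fedosov's deformation quantization \cite{Fedosov}, and they evaluated the partition function by localizing with respect to a circle action. In this paper we carry out both steps for Chern-Simons theory in three dimensions. Our main result (Theorem \ref{main-thm}) is
\[
\boxed{\ \text{Feynman series } Z(M,\rho)\ =\ \text{Fedosov pairing of the skein states of a Heegaard splitting}\ }
\]
up to a framing factor independent of $\rho$. It holds for every closed oriented $M$ and every irreducible acyclic flat $SL_2(\C)$-connection. This includes the holonomy of any closed hyperbolic manifold. The right side is constructed in Section \ref{sect:2} from the Kauffman bracket, with no reference to Feynman integrals.

The proof has three steps. First we choose propagators which, on a long neck $\Sigma\times\R$, are basic for translation and become $\pm\frac12$ times the Poisson tensor of $H^1(\Sigma)$ at large distances. A cluster of vertices that is free to slide along the neck then contributes zero. What remains are the Feynman rules of \cite{GLL}, and we obtain an exact gluing formula at all loops (Theorem \ref{thm-gluing}). The same argument on a spherical neck gives the Kauffman relation. Next we show that adding an external leg to a graph has the same effect as changing the background. This yields an Abelian connection on the character variety for which Wilson loops and handlebody states are flat (Theorem \ref{thm-connection}). Finally, such a structure is unique (Proposition \ref{prop-unique}).

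One constant in each genus is left, and we fix it by localization. If $M$ has a circle action without fixed points, there is a propagator for which every Feynman integral vanishes (Theorem \ref{thm-seifert}). For Brieskorn spheres this shows that the series in \eqref{witten} at the irreducible connections are indeed the Feynman series (Corollary \ref{cor-brieskorn}), as predicted by Beasley and Witten \cite{BW}. For general $M$ we do not prove the analytic half of \eqref{witten}. We also do not treat reducible or degenerate connections.

Several ideas are borrowed. Normalizing a propagator across a collar goes back to Kuperberg and Thurston \cite{KT} and Lescop \cite{Lescop-book}. The dependence of the effective action on the background is studied for closed manifolds by Mnev and Wernli \cite{MW}. Lagrangian modules in Fedosov's setting appear in work of Nest and Tsygan \cite{NT}, and their tensor products are studied by Gunningham and Safronov \cite{GS}.

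\medskip\noindent\textbf{Conventions}
\begin{itemize}
\item Surfaces and three-manifolds are oriented. We let $\g=\mathfrak{sl}_2(\C)$, with the trace form and the Casimir tensor $\Omega\in\g\otimes\g$.
\item For a flat connection $\rho$, the cohomology of $X$ has coefficients in the adjoint bundle $\g_\rho$, and that of $X\times X$ in $\g_\rho\boxtimes\g_\rho$. On a closed three-manifold $M$ we call $\rho$ \emph{non-degenerate} if it is irreducible and $H^\bullet(M)=0$.
\item We put $\hbar=\kappa^2$. A series in $\kappa$ and vector variables $y$ is \emph{even} if it is invariant under $(\kappa,y)\mapsto(-\kappa,-y)$.
\item We let $\beta\in\hbar\,\C[[\hbar]]$ denote the framing anomaly (Appendix \ref{app-feynman}). The symbol $\doteq$ means equality up to a factor $e^{c\beta}$, where $c\in\R$ does not depend on the flat connection.
\item The variable $\eps$ satisfies $\eps^2=0$. All constructions below also work over $\C[\eps]$.
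\end{itemize}

\section{Fedosov quantization of the skein algebra}\label{sect:2}

In this section we describe the Hamiltonian side. We show that the skein algebra has at most one realization by Fedosov's method, and we use it to attach a power series to a Heegaard splitting and a non-degenerate connection.

\subsection{Linear symplectic structure}
Let $H$ be a complex symplectic vector space with Poisson tensor $\Pi\in H\otimes H$. For $T\in H\otimes H$ put $\pa_T=T^{ij}\pa_i\otimes\pa_j$, and for symmetric $B$ put $\Delta_B=\frac12B^{ij}\pa_i\pa_j$.

\subsubsection{Weyl algebra}
\begin{defn}
The Weyl algebra is $W=\C[H][[\kappa]]$ with the product $f\star g=\Mult e^{\pa_\Pi/2}(f\otimes g)$, where $\Mult$ is commutative multiplication.
\end{defn}
The fiber coordinates of \cite{GLL} are $\kappa$ times ours. For $v\in H$, let $\ell_v$ be the linear function with $[\ell_v,f]=\pa_vf$. Quadratic forms, acting by commutator, are identified with $\mathfrak{sp}(H)$. Let $\cG$ be the semidirect product of $\Sp(H)$ with the group of even elements of $1+\kappa W$. We regard its Lie algebra as lying in $W/\C$. If $y^i$ is a basis of $H^*$, then any elements $y^i+O(\kappa)$ generate $W$ topologically, so anything commuting with them is a scalar.

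\subsubsection{Fock modules}
For a Lagrangian subspace $L$, let $I_L\subset H^*$ be its annihilator. We have a left and a right module
\[
F_L=W/W\star I_L,\qquad F'_L=W/I_L\star W .
\]
Let $L'$ be a Lagrangian complement of $L$. Choose bases $a_i$ of $L$ and $b^i$ of $L'$ with $\Pi=\sum (b^i\otimes a_i-a_i\otimes b^i)$, and put
\begin{equation}\label{B}
\Pi_+=\sum b^i\otimes a_i,\qquad B=\Pi_+-\tfrac12\Pi .
\end{equation}
The tensor $B$ is symmetric, and
\begin{equation}\label{wick}
e^{\Delta_B}(f\star g)=\Mult e^{\pa_{\Pi_+}}(e^{\Delta_B}f\otimes e^{\Delta_B}g).
\end{equation}
Hence $[f]\mapsto (e^{\Delta_B}f)|_L$ identifies $F_L$ with $\C[L][[\kappa]]$, and restriction to $L'$ does the same for $F'_{L'}$. Another choice of $L'$ changes $B$ by a tensor $B_0\in\mathrm{Sym}^2L$, and changes the first identification by $e^{\Delta_{B_0}}$. The pairing
\[
F'_{L'}\otimes_WF_L\to\C[[\kappa]],\qquad \langle[f],[g]\rangle=e^{\Delta_B}(f\star g)(0),
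\]
is invariant under $\cG$, which carries Fock modules to Fock modules.

We will differentiate families $\Psi_s=[f_s]\in F_{L_s}$. Choose a quadratic form $m$ whose flow induces the motion of $L_s$, and put
\begin{equation}\label{fock-derivative}
\dot\Psi=[\dot f+f\star m].
\end{equation}
This does not depend on the representative $f$. A different $m$ changes it by an element of $\C\Psi$, because a quadratic form that vanishes on $L$ is congruent to a constant in $F_L$. For a path $u_s$ in $\cG$, the derivative of $u_s\Psi$ is $\dot uu^{-1}\star u\Psi$ modulo $\C\,u\Psi$.

\subsection{The character variety}
Let $\Sigma$ be a closed surface of genus $g\geq3$, and let $\M$ be the moduli space of irreducible flat $SL_2(\C)$-connections on it. This is a connected complex manifold with $T_\rho\M=H^1(\Sigma)$, and it carries the Atiyah-Bott-Goldman symplectic form $\omega$. We use the following standard facts.
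\begin{itemize}
\item The unitary locus $\M^u$ is totally real of half dimension, and it is the moduli space of stable bundles of rank two with trivial determinant. It is simply connected \cite{DU}. It contains complete curves, and $\omega$ restricts to a multiple of a K\"ahler form, so \emph{$\omega$ is not exact}. By \cite{Hitchin}, $\M$ is diffeomorphic to a smooth variety having $T^*\M^u$ as a dense Zariski open set, so \emph{$\M$ is simply connected}.
\item For a handlebody $Y$ bounded by $\Sigma$, the connections that extend over $Y$ form a connected Lagrangian submanifold $\cL_Y\subset\M$.
\item Fix $A\in-1+\hbar\,\C[[\hbar]]$. Let $\Sk(\Sigma)$ be the $\C[[\hbar]]$-algebra of framed links in $\Sigma\times\R$ modulo the Kauffman relations with variable $A$. Sending a knot to minus the trace of its holonomy identifies $\Sk(\Sigma)/\hbar$ with the coordinate ring of the character variety, in which $\M$ is a smooth open set \cite{BFK,PS}.
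\end{itemize}

\begin{lem}\label{lem-2form}
A closed holomorphic $2$-form $\sigma$ on $\M$ that is invariant under the mapping class group is a constant multiple of $\omega$.
\end{lem}
\begin{proof}
Let $c$ be a nonseparating simple closed curve. Consider the part of $\M^u$ where $\rho(c)$ has eigenvalues $e^{\pm iu}$ with $0<u<\pi$. By \cite{Goldman,GX}, a multiple $X_c$ of the Hamiltonian vector field of $u$ generates a periodic flow $\Phi_s$, and the Dehn twist along $c$ is $\rho\mapsto\Phi_{u(\rho)}\rho$. Invariance under the $n$-th power of the twist gives, at $\rho$,
\[
\sigma=\sigma_n+n\,du\wedge\iota_{X_c}\sigma_n,\qquad \sigma_n=(\Phi_s^*\sigma)|_{s=nu(\rho)} .
\]
Divide by $n$ and let $n\to\infty$ along a sequence with $\sigma_n\to\sigma$. We get $du\wedge\iota_{X_c}\sigma=0$, so $\iota_{X_c}\sigma=\lambda_c\,\iota_{X_c}\omega$ for a number $\lambda_c$.

If $c$ and $c'$ meet once, then $\omega(X_c,X_{c'})$ is a nonzero multiple of $\tr\rho(cc')-\tr\rho(cc'^{-1})$ \cite{Goldman}. It is therefore nonzero at almost every $\rho$, and there $\lambda_c=\lambda_{c'}$. Any two nonseparating curves are joined by a chain of such pairs. Moreover the $X_c$ span the tangent space, since the coordinate ring is generated by traces of simple curves that are products of at most three distinct standard generators or their inverses \cite{GX}. Thus $\sigma=\lambda\omega$ on $\M^u$ for a function $\lambda$. By holomorphy the same holds on $\M$, and $d\sigma=0$ makes $\lambda$ constant.
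\end{proof}

\subsection{Abelian connections and states}
\begin{defn}\label{defn-model}
A \emph{Fedosov model} of $\Sk(\Sigma)$ consists of an open cover of $\M$ and the following smooth data on each open set: a Darboux frame of $T\M$, an algebra homomorphism $a\mapsto O_a$ from $\Sk(\Sigma)$ to even $W$-valued functions, and an even $1$-form $\gamma$ with values in $\kappa^{-1}W/\C$. On overlaps we are given a cocycle $u$ with values in $\cG$, lifting the changes of frame and acting by
\[
O_a\mapsto uO_au^{-1},\qquad \gamma\mapsto u\gamma u^{-1}+du\,u^{-1}.
\]
We require that
\begin{align}
O_a&=a(\rho)+\kappa\,d_\rho a+O(\kappa^2),\label{symbol}\\
dO_a&=[\gamma,O_a],\label{flat}\\
d\gamma-\tfrac12[\gamma,\gamma]&=\lambda\,\omega\quad\text{for some }\lambda\in\C((\hbar)).\label{fedosov}
\end{align}
Here $a(\rho)$ and $d_\rho a$ are the value and the differential of $a$ modulo $\hbar$. An isomorphism of models is a collection of $\cG$-valued functions, inducing the identity of $T\M$, that intertwines all the data.
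\end{defn}

The structure group can always be reduced to $\Sp$. Then $d-[\gamma,-]$ is an Abelian connection on the Weyl bundle, and \eqref{fedosov} is Fedosov's equation. Working modulo $\C$ discards the one-loop factor of \eqref{witten}.

We picture $\Sigma\times\R$ horizontally, so that a handlebody can be attached on the right or on the left.

\begin{defn}\label{defn-state}
A \emph{state} of a right handlebody $Y$ is a smooth even section $\Psi=1+O(\kappa)$ of the bundle of Fock modules $F_{T_\rho\cL_Y}$ over $\cL_Y$ such that
\begin{enumerate}
\item $O_a\star\Psi=O_{a'}\star\Psi$ whenever the framed links $a,a'$ are isotopic in $Y$, and
\item $d\Psi=\gamma\star\Psi$ modulo $\C\Psi$ along $\cL_Y$.
\end{enumerate}
States $\Psi'$ of left handlebodies are defined likewise with right modules, and satisfy $d\Psi'=-\Psi'\star\gamma$.
\end{defn}

\begin{prop}\label{prop-unique}
Any two Fedosov models are isomorphic. The isomorphism is unique up to a constant in $1+\hbar\,\C[[\hbar]]$, and so is the state of a given handlebody.
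\end{prop}
\begin{proof}
Fix $\rho$, and let $\mathfrak m\subset\Sk(\Sigma)$ be the kernel of $a\mapsto a(\rho)$. Choose $a_i\in\mathfrak m$ that reduce to local coordinates. Together with $\hbar$ they span $\mathfrak m/\mathfrak m^2$. So each $b\in\Sk(\Sigma)$ is, $\mathfrak m$-adically, a noncommutative power series in $\hbar$ and the $a_i$. Since $O_{\mathfrak m}\subset\kappa W$, the same series expresses $O_b$ through $x_i=\kappa^{-1}O_{a_i}$.

By \eqref{symbol} the ordered monomials in the $x_i$ are a topological basis of $W$. Hence $W$ is presented by the relations $[x_i,x_j]=O_{b_{ij}}$, where $\hbar b_{ij}=[a_i,a_j]$. Written in the $x_i$, these relations are the same in every model. So a unique automorphism of $W$, congruent to the identity modulo $\kappa$, carries the first map $O$ to the second. All derivations of the polynomial Weyl algebra are inner. Therefore this automorphism is conjugation by an even element of $1+\kappa W$, unique up to a scalar. Locally we can choose this element smoothly in $\rho$, and a partition of unity applied to the logarithms of the scalars makes the choices compatible.

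We may now assume that the two models differ only in $\gamma$. By \eqref{flat} the difference is a scalar $1$-form $\theta$ with values in $\hbar\,\C[[\hbar]]$, and by \eqref{fedosov} $d\theta$ is a constant multiple of $\omega$. As $\omega$ is not exact, $\theta$ is closed. As $\M$ is simply connected, $\theta=df$, and $e^{f}$ is an isomorphism. An automorphism of a model is a scalar function $u$ with $du=0$.

For states, let $\mu$ be a meridian of $Y$ and let $x\in\pi_1\Sigma$. Sliding over the meridian disc gives knots $a,a'$ in the classes $x,\mu x$ that are isotopic in $Y$. Up to sign, the differential of $a-a'$ sends a group cocycle $z$ to $\tr(z(\mu)\rho(x))$. The matrices $\rho(x)$ span $M_2(\C)$, so these differentials span $I_L$ for $L=T_\rho\cL_Y$. Thus condition (1) says that $\Psi\in\C[L][[\kappa]]$ is killed by operators $\pa_i+O(\kappa)$, one for each coordinate. By induction on the order in $\kappa$, it is determined by its value at $0\in L$. So two states differ by a scalar function, which is constant by (2).
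\end{proof}

\subsection{The skein amplitude}\label{sec-amplitude}
Suppose that a model exists and that every handlebody has a state. This will follow from Theorem \ref{thm-connection}.

A diffeomorphism $\phi$ of $\Sigma$ transports the model to another model. We call an isomorphism between the two a \emph{lift} of $\phi$. It carries states of $Y$ to states of $\phi Y$. If $c$ bounds a disc in a handlebody $Y_c$, the Dehn twist $t_c$ preserves $Y_c$. By Proposition \ref{prop-unique} there is a unique lift $\tilde t_c$ that fixes the states of $Y_c$.

Fix a left handlebody $X$ and a right handlebody $Y$, with states $\Psi'_X$ and $\Psi_Y$. A \emph{Heegaard word} $w$ is a product $\phi=t_{c_1}^{\pm1}\cdots t_{c_k}^{\pm1}$ together with a choice of the $Y_{c_j}$. It defines $M_w=X\cup\phi Y$ and $\tilde w=\tilde t_{c_1}^{\pm1}\cdots\tilde t_{c_k}^{\pm1}$. Every closed connected three-manifold arises this way in all large genera. By Mayer-Vietoris, the non-degenerate connections on $M_w$ are the transverse intersection points of $\cL_X$ and $\cL_{\phi Y}$. Fix also a word $w_0$ for the Poincar\'e sphere and an irreducible connection $\rho_0$ on it.

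\begin{defn}\label{defn-amplitude}
For a non-degenerate connection $\rho$ on $M_w$, the \emph{skein amplitude} is
\[
Z^{\Sk}(w,\rho)=\frac{\langle\Psi'_X,\tilde w\Psi_Y\rangle_\rho}{\langle\Psi'_X,\tilde w_0\Psi_Y\rangle_{\rho_0}} .
\]
\end{defn}
By Proposition \ref{prop-unique}, it depends neither on the model nor on the states.

\begin{rmk}\label{rmk-parameter}
The commutator in $\Sk(\Sigma)$ is proportional, to first order, to $A+1$ times the Poisson bracket \cite{BFK}. So \eqref{symbol} forces $A'(0)$ to have one particular nonzero value. Replacing $\kappa$ by $\kappa(1+O(\hbar))$ changes none of the definitions above. Hence $Z^{\Sk}$ is a well-defined power series in $A+1$, whatever the higher coefficients of $A(\hbar)$ may be.
\end{rmk}

\section{Three-dimensional Chern-Simons theory}\label{sect:3}

In this section we show that the Feynman integrals of Chern-Simons theory supply a Fedosov model and its states. The Feynman rules and the necessary facts on configuration spaces are collected in the appendices.

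\subsection{Propagators and states}
Let $X$ be a Riemannian three-manifold with a metric connection $\nabla$ on $TX$ and a flat connection $\rho$. The boundary of the configuration space $C_2(X)$ is the unit sphere bundle of $X$. It carries the global angular form $\varpi$ of $\nabla$, which is closed and odd under the antipodal map \cite{BC}.

\begin{defn}
A \emph{propagator} is a closed admissible $2$-form $P$ on $C_2(X)$ with values in $\g_\rho\boxtimes\g_\rho$, odd under exchange of the two points, whose boundary value is $\varpi\,\Omega+\xi$ with $\xi$ pulled back from $X$.
\end{defn}

Admissibility is a slight weakening of smoothness (Appendix \ref{app-config}). The Hodge propagator of \cite{AS} is an example.

\begin{lem}\label{lem-extend}
A propagator given outside a compact subset of $X\times X$ extends to $X$, after enlarging the compact set, provided $H^3_c(X\times X)=0$.
\end{lem}
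\begin{proof}
Extend $\varpi\,\Omega$ to a collar of the boundary and cut it off, obtaining a form $P_0$. Interpolate between $P_0$ and the given form. The differential of the result is a compactly supported cocycle in the complex $\cR$ of Lemma \ref{lem-admissible}. Subtract a compactly supported primitive and antisymmetrize.
\end{proof}

\subsubsection{Necks}
Let $\Sigma$ be a closed Riemannian surface, possibly disconnected, and give $\Sigma\times\R$ the product metric and its Levi-Civita connection. We write $t$ for the coordinate on $\R$. A form is \emph{basic} if it is invariant and horizontal for simultaneous translation of all points.

Let $\rho$ be irreducible on each component of $\Sigma$. Then $H^\bullet(\Sigma)$ equals $H=H^1(\Sigma)$, and the class of the diagonal in $H^2(\Sigma\times\Sigma)=H\otimes H$ is the Poisson tensor $\Pi$. (We normalize $\omega$ accordingly.) Given a linear choice $e:H\to\Omega^1(\Sigma,\g_\rho)$ of closed representatives, a tensor $T\in H\otimes H$ defines a $2$-form $T(e,e)$ on $\Sigma\times\Sigma$.

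\begin{defn}
A \emph{neck datum} $\mathsf d$ consists of $\rho$, a Darboux basis of $H$, a choice of $e$, and a basic propagator $P_{\mathsf d}$ on $\Sigma\times\R$ such that, for some $R>0$,
\[
P_{\mathsf d}(x,x')=\tfrac12\Pi(e,e)\qquad\text{when } t(x)\leq t(x')-R .
\]
\end{defn}

Neck data exist. Indeed, apply the proof of Lemma \ref{lem-extend} to the quotient $\Sigma\times\Sigma\times\R$. The obstruction lies in $H^3_c=H^2(\Sigma\times\Sigma)$. It is the difference between the class of the diagonal and the jump $\Pi(e,e)$ between the two ends, so it vanishes.

\subsubsection{Pieces}
A \emph{piece} is a three-manifold $Y$, consisting of a compact core and an end $\Sigma\times(-\infty,0]$, with a flat connection that is irreducible on each component of $\Sigma$ and satisfies $H^i(Y)=0$ for $i\neq1$. We extend $t$ by zero on the core. By duality $H^\bullet_c(Y)$ is concentrated in degree $2$. Therefore $H^1(Y)$ embeds as a Lagrangian $L\subset H$, and
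\begin{equation}\label{vanishing}
H^2_c(Y\times Y)=H^3_c(Y\times Y)=0 .
\end{equation}
Examples are handlebodies with irreducible connections, closed manifolds with non-degenerate connections, and the cylinder over a surface with an irreducible connection.

Fix a neck datum $\mathsf d$ and a Lagrangian complement $L'$, with $a_i,b^i,B$ as in \eqref{B}. Extend $e(y)$, for $y\in L$, to closed $1$-forms $\eta(y)$ on $Y$. By Lemma \ref{lem-extend} there is a propagator with
\begin{equation}\label{normal-form}
P(x,x')=\begin{cases}P_{\mathsf d}+B(e,e)&\text{if } t(x),t(x')<0,\\ \sum_i e(b^i)(x)\wedge\eta(a_i)(x')&\text{if } t(x)\leq t(x')-R.\end{cases}
\end{equation}
The two lines agree where both apply, by \eqref{B}.

All these choices can be made smooth on $C_2$, and locally holomorphic in $\rho$. For this, note that a finite good cover reduces each equation that we solved to a linear system whose ranks do not depend on $\rho$.

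\begin{defn}
For a framed link $K$ in the core of $Y$, the \emph{Feynman state} is
\begin{equation}\label{state}
\Psi_{Y,K}(y)=(-1)^{\#K}e^{-\alpha\tw(K)}\sum_\Gamma\frac{\kappa^{|V(\Gamma)|}}{|\Aut\Gamma|}\int_{C_\Gamma}w_\Gamma(P,\eta(y))\ \in\ \C[L][[\kappa]]\cong F_L .
\end{equation}
The edges of $\Gamma$ carry $P$ and its legs carry $\eta(y)$. The remaining notation is explained in Appendix \ref{app-feynman}. We omit $K$ when it is empty.
\end{defn}

To see that the integrals converge, consider the $t$-coordinates of the vertices on one component of the end, together with $0$. Call a bounded complementary interval of length greater than $R$ a \emph{gap}. Suppose there is a gap, and consider the cluster of vertices beyond the last one. By \eqref{normal-form}, each of its half-edges contributes exactly one to the form degree in the variables of the cluster. So the cluster carries a form of top degree. This form is basic, hence zero. Thus the integrand is supported on the compact set of configurations without gaps. The state is even, because every vertex has odd valence.

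\begin{prop}\label{prop-invariance}
The class $\Psi_{Y,K}\in F_L$ does not depend on $L'$, $\eta$ or $P$, and it is an isotopy invariant of $K$. Along a family of metrics and connections $\nabla$, fixed on the end, it is multiplied by $\exp(\beta\int_{[0,1]\times Y}p_1)$.
\end{prop}
\begin{proof}
Changing $L'$ adds a tensor $B_0\in\mathrm{Sym}^2L$ to $B$. We may then add $B_0(\eta,\eta)$ to $P$, which applies $e^{\Delta_{B_0}}$ to \eqref{state}. This is the same as the change in the identification $F_L\cong\C[L][[\kappa]]$.

Since $H^1_c(Y)=0$, two choices of $\eta$ extend to a closed form on $[0,1]\times Y$ that is fixed on the end. By \eqref{vanishing}, two propagators extend to a closed form on $[0,1]\times C_2(Y)$ satisfying \eqref{normal-form}. The integrands are still compactly supported, by the gap argument. Now apply Lemma \ref{lem-stokes}.
\end{proof}

For a closed manifold $M$, put $\cs(\nabla)=\int_Vp_1-3\,\mathrm{sign}(V)$, where $V$ is any four-manifold bounded by $M$, with a connection extending $\nabla$ as a product near the boundary. The \emph{Axelrod-Singer series} is the topological invariant
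\[
Z(M,\rho)=e^{-\beta\cs(\nabla)}\,\Psi_M .
\]
We can now state our main result.

\begin{thm}\label{main-thm}
There is a universal series $A(\hbar)\in-1+\hbar\,\C[[\hbar]]$ for which Fedosov models and handlebody states exist in every genus $g\geq3$. For every Heegaard word $w$ there is a real number $c$ such that
\[
Z(M_w,\rho)=e^{c\beta}\,Z^{\Sk}(w,\rho)
\]
for all non-degenerate flat $SL_2(\C)$-connections $\rho$ on $M_w$.
\end{thm}

\begin{rmk}\label{rmk-anomaly}
The series $\beta$ is the weight of the coefficient of $p_1$ in the Maurer-Cartan element that Khoroshkin and Willwacher \cite{KW} attach to the action of $SO(3)$ on configurations in $\R^3$. By their computation this coefficient is a multiple of the theta graph, so $\beta$ is linear in $\hbar$. The factor $e^{c\beta}$ therefore affects only the two-loop term of $\log Z$. Our proofs do not use this.
\end{rmk}

\subsection{The gluing formula}
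A piece whose end points to the right is a piece for the reversed surface, and its state $\Psi'$ lies in a right module.

The cylinder $C=\Sigma\times\R$ has two ends. Its Lagrangian is the diagonal in $H\oplus\overline H$, and we take the antidiagonal as the complement. The Fock module is then $W$, viewed as a bimodule, and \eqref{normal-form} says that $P=P_{\mathsf d}$ on each end and $P=\frac12\Pi(\eta,\eta)$ when $x$ is far to the left of $x'$.

\begin{thm}\label{thm-gluing}
Let $X$ and $Y$ be pieces with a connected right end and a connected left end respectively, and let $C,C'$ be cylinders. All of them may contain links. If the ends to be joined have the same neck datum, then
\[
\Psi_{C\cup C'}=\Psi_C\star\Psi_{C'},\qquad \Psi_{C\cup Y}=\Psi_C\star\Psi_Y,\qquad \Psi_{X\cup Y}=\langle\Psi'_X,\Psi_Y\rangle .
\]
In the last formula the connection on $X\cup Y$ is assumed to be non-degenerate.
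\end{thm}
\begin{proof}
Consider $X\cup Y$ first. The two Lagrangians are transverse, and we use each as the complement of the other. Join the cores by a neck $\Sigma\times[0,\Lambda]$. Changing $\Lambda$ produces no Pontryagin form, so we may take it as large as we wish. The propagators of $X$ and $Y$ agree on the neck. For $x$ in the core of $X$ and $x'$ in the core of $Y$, put $P=\Pi_+(\eta_X,\eta_Y)$. By \eqref{normal-form}, these forms fit together into a propagator on $X\cup Y$.

Take a graph with $n$ vertices and let $\Lambda>(n+1)R$. Mark $0$, $\Lambda$ and the $t$-coordinates of the vertices in the neck. There is at least one gap. If there are two, the vertices between consecutive gaps can be translated together, and every form in the integrand is basic for this motion. The integrand then vanishes, since it has top degree.

So only configurations with exactly one gap contribute. They form a disjoint union, indexed by the splittings of the set of vertices into a left and a right part. Each part of the union is the product of the gapless configurations in $X$ and the gapless configurations in $Y$. Every edge crossing the gap carries $\Pi_+(\eta_X,\eta_Y)$. By Fubini's theorem the sum over graphs is $e^{\pa_{\Pi_+}}(\Psi'_X\otimes\Psi_Y)$ evaluated at the origin, which is the pairing.

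For $C\cup Y$, add $B(\eta,\eta)$ to the propagator of $C$, which replaces $\Psi_C$ by $e^{\Delta_B}\Psi_C$. The same argument gives the restriction to $L$ of $\Mult e^{\pa_{\Pi_+}}(e^{\Delta_B}\Psi_C\otimes\Psi_Y)$. This is $\Psi_C\star\Psi_Y$ by \eqref{wick}. For $C\cup C'$ the crossing edges carry $\frac12\Pi$, which gives the Moyal product.
\end{proof}

Let $\mathsf d',\mathsf d$ be neck data with gauge equivalent connections. The empty cylinder with left end $\mathsf d'$ and right end $\mathsf d$ has a state in $1+\kappa W$. Together with the change of Darboux basis, it defines an element
\[
U(\mathsf d',\mathsf d)\in\cG .
\]
If the two metrics agree we use the product metric on the cylinder. Otherwise $U$ is defined up to $\doteq$. The gap argument gives $U(\mathsf d,\mathsf d)=1$. Theorem \ref{thm-gluing} and Proposition \ref{prop-invariance} give
\begin{equation}\label{cocycle}
U(\mathsf d'',\mathsf d')\,U(\mathsf d',\mathsf d)=U(\mathsf d'',\mathsf d),\qquad \Psi_Y^{\mathsf d'}=U(\mathsf d',\mathsf d)\,\Psi_Y^{\mathsf d}.
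\end{equation}

\subsection{Observables}
\begin{prop}\label{prop-kauffman}
There is a series $A\in-1+\hbar\,\C[[\hbar]]$ such that, for every piece $Y$, the map $K\mapsto\Psi_{Y,K}$ satisfies the Kauffman relations with variable $A$.
\end{prop}
\begin{proof}
Give $\R^3$ a metric with an end $S^2\times(-\infty,0]$, and the trivial flat connection. The diagonal of $S^2$ is dual to $\vol(x)+\vol(x')$, and $H^3_c(\R^6)=0$. So there is a propagator $p\,\Omega$ with $p$ a scalar form, basic on the end, such that $p=\pm\vol(x)$ when $x$ lies at least $R$ further out than $x'$.

Let $N\subset N'$ be two long truncations of this manifold, differing by a collar of length $2R$. After changing the metric of $Y$, identify $N'$ with a given ball in the core. Choose $\eta$ to vanish on $N'$. Since $H^3_c(Y)=0$, the form $\pm\vol\,\Omega$ extends from the collar to a closed compactly supported form $\nu$ on $Y\setminus N$. We claim that $P$ can be chosen so that, for $x'\in N$,
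\begin{equation}\label{ball}
P(x,x')=p\,\Omega\ \text{ if } x\in N',\qquad P(x,x')=\nu(x)\ \text{ if } x\notin N'.
\end{equation}
On $Y\times N$ the difference between \eqref{ball} and a given propagator has a class in $H^2_c(Y)\otimes\g$. We kill this class by adding to $\nu$ a closed form supported outside $N'$. Since $H^1(N\times N)=0$, the difference is then exact, with compact supports, on $(Y\times N)\cup(N\times Y)$. Extending a primitive proves the claim.

Let $K$ run through the neck of $N$ in four lines parallel to the $t$-axis, with constant framing, and end inside in a tangle $T$. As in Theorem \ref{thm-gluing}, only configurations with exactly one gap in this neck contribute. An edge crossing the gap has degree zero in its inner endpoint. If such an edge is present, the form on the inner cluster has less than top degree. So no edge crosses the gap, and $\Psi_{Y,K}$ is the contraction of an outer tensor, independent of $T$, with an inner tensor
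\[
\psi_T\in\big((\C^2)^{\otimes4}\big)^{SL_2}[[\hbar]],
\]
independent of $Y$ and $\rho$. Here we identify $\C^2$ with its dual by the invariant skew form.

This contraction comes with a sign that depends only on how the strands are connected. Let $T_\times$ be a crossing and let $T_0,T_\infty$ be its smoothings. At $\kappa=0$ the three states add up to zero for all outer holonomies and all ways of connecting the strands, because $\tr x\tr y=\tr xy+\tr xy^{-1}$. So the signs can be absorbed into the $\psi_T$ once and for all. The space of invariants has dimension two. Hence
\[
\psi_{T_\times}=A\,\psi_{T_0}+A'\,\psi_{T_\infty},\qquad A\equiv A'\equiv-1 \pmod\hbar .
\]
In the same way a trivial circle in $N$ contributes a universal factor $\delta$. The second Reidemeister move now gives
\[
(AA'-1)\Psi_{Y,K_0}+(A^2+A'^2+AA'\delta)\Psi_{Y,K_\infty}=0
\]
for any two links $K_0,K_\infty$ that differ by $T_0,T_\infty$. At $\kappa=0$ these states can be $\tr x\tr y$ and $-\tr xy$, which are not proportional as functions of the holonomies $x,y$. Therefore $A'=A^{-1}$ and $\delta=-A^2-A^{-2}$.
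\end{proof}

From now on $\Sk(\Sigma)$ is defined with this $A$. For a link $a\subset\Sigma\times\R$, let $O^{\mathsf d}_a\in W$ be the state of the cylinder containing $a$, computed with $P_{\mathsf d}$.

\begin{cor}\label{cor-observables}
The map $O^{\mathsf d}$ is an algebra homomorphism $\Sk(\Sigma)\to W$ satisfying \eqref{symbol}. Conjugation by $U(\mathsf d',\mathsf d)$ carries $O^{\mathsf d}$ to $O^{\mathsf d'}$, and $O_a\star\Psi_Y=\Psi_{Y,a}$.
\end{cor}
\begin{proof}
A graph with one vertex contributes only if that vertex lies on the link, since otherwise its integrand is basic. Such graphs give the derivative of the holonomy, which proves \eqref{symbol}. The other statements follow from Proposition \ref{prop-kauffman}, Theorem \ref{thm-gluing} and isotopy invariance.
\end{proof}

\subsection{Background independence}
So far $\rho$ has been fixed. We now move it in a direction $v$.

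Let $Y$ be a piece with a smooth propagator, let $v\in L$, and put $\zeta=\eta(v)$. Let $P*P$ be the amplitude of one bulk vertex carrying the leg $\zeta$ and two propagators with free endpoints. Let $P*\eta$ be the amplitude of one bulk vertex carrying the legs $\zeta$ and $\eta$ and one such propagator. We define
\begin{equation}\label{shift}
\rho^v=\rho+\eps\zeta,\qquad P^v=P+\eps\,P*P,\qquad \eta^v=\eta+\eps\,P*\eta .
\end{equation}
Applied to $(\rho,P_{\mathsf d},e)$, for any $v\in H$, the same formulas define $\mathsf d^v=(\rho^v,P^v_{\mathsf d},e^v)$. Finally, let $Q(y)$ be the quadratic form on $L$ given by the graph with one bulk vertex and the legs $\zeta,\eta(y),\eta(y)$.

\begin{lem}\label{lem-shift}
The triple $\mathsf d^v$ is a neck datum. The forms $P^v,\eta^v$ satisfy \eqref{normal-form} for $\mathsf d^v$, for the Lagrangian $L^v=\{y+\eps\sum\pa_iQ(y)\,b^i\}$, and for the complement $L'$.
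\end{lem}
\begin{proof}
Let $z$ be the position of the bulk vertex. The integrand contains $dt(z)$ only if $z$ is in the core or within $R$ of a free endpoint, so the integrals converge. By Lemma \ref{lem-admissible}, $P*P$ is admissible and its boundary value is pulled back from $Y$. Stokes' theorem in $z$ gives one term for each collision of $z$ with a free endpoint, and these terms cancel the action of $\eps\zeta$ on $P$ and on $\eta$. There is no term at infinity, since it would integrate a $3$-form over $\Sigma$. So $P^v$ is a propagator and $\eta^v$ is closed, both for $\rho^v$.

On the cylinder, fiber integrals of basic forms are basic. For endpoints at distance more than $2R$, the regions near the two endpoints contribute $\frac12\Pi(P_{\mathsf d}*e,e)$ and $\frac12\Pi(e,P_{\mathsf d}*e)$. So $P^v_{\mathsf d}=\frac12\Pi(e^v,e^v)$ there. The jump of a propagator is the class of the diagonal, so the basis is still a Darboux basis.

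On $Y$, take the free endpoints in the region $t<-R$ and insert \eqref{normal-form}. The part of the integral with $z$ in the end replaces $P_{\mathsf d}$ and $e$ by $P^v_{\mathsf d}$ and $e^v$. The part with $z$ in the core adds $\eps\sum\pa_iQ(y)\,e(b^i)$ to $\eta(y)$, and adds $\eps\sum\pa_i\pa_jQ\;b^i\otimes b^j$ to $B$. These are exactly the changes required by \eqref{B} for $L^v$.

If instead $t(x)\leq t(x')-2R$, the region near $x$ contributes $\sum(P_{\mathsf d}*e(b^i))\wedge\eta(a_i)$ to $P*P$, and the rest contributes $\sum e(b^i)\wedge(P*\eta(a_i))$. This gives the second line of \eqref{normal-form}, after enlarging $R$ and the core.
\end{proof}

\begin{lem}\label{lem-leg}
Let $\Psi^v$ be the state of $(Y,K)$ computed with \eqref{shift}. Then, in the sense of \eqref{fock-derivative},
\[
\frac{d}{d\eps}\Psi^v=\kappa^{-1}\ell_v\star\Psi\quad\text{modulo }\C\Psi .
\]
\end{lem}
\begin{proof}
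Use the coordinates $y=\sum q^ia_i+p_ib^i$ on $H$, so that $[p_i,q^j]=\delta_i^j$. Represent $\Psi^v$ by a polynomial $f+\eps\dot f$ in the $q^i$. The series $\kappa^{-1}\pa_vf$ is the sum over graphs with one marked leg $\zeta$, where the vertex carrying that leg is not counted in the power of $\kappa$.

Erase this leg and its vertex. If the vertex was on the link, the term is the variation of a parallel transport. If it was a bulk vertex, we obtain a graph with one marked edge carrying $P*P$, or with one marked leg carrying $P*\eta$. (For a loop the marked edge carries the boundary value of $P*P$.) These are precisely the terms of $\dot f$. There are two exceptions, both of which are connected components with a single vertex: the graph $Q$, and the vertex carrying $\zeta$ and a loop, whose value is a number $\theta$. Thus
\[
\kappa^{-1}\pa_vf=\dot f+(Q+\theta)f .
\]
The annihilator of $L^v$ is spanned by $p_i-\eps\,\pa_iQ=p_i+\eps[Q,p_i]$, so we may take $m=Q$ in \eqref{fock-derivative}. Since $\ell_v\star[f]=[\pa_vf]$, the lemma follows.
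\end{proof}

We apply this to cylinders. The Fock module of the graph of $h\in\Sp(H)$ is the bimodule $Wh$, and \eqref{fock-derivative} becomes the ordinary derivative. For the translation invariant cylinder we have $Q=\theta=0$. Writing $U=U(\mathsf d',\mathsf d)$, and $\ell'_v$ for $\ell_v$ in the basis of $\mathsf d'$, we obtain
\begin{equation}\label{leg-cylinder}
\frac{d}{d\eps}O^{\mathsf d^v}_a=\kappa^{-1}[\ell_v,O^{\mathsf d}_a],\qquad
\frac{d}{d\eps}U(\mathsf d'^{\,v},\mathsf d^v)\,U^{-1}=\kappa^{-1}(\ell'_v-U\ell_vU^{-1})\ \text{ modulo }\C .
\end{equation}

\subsubsection{The Abelian connection}
Fix a metric on a surface $\Sigma$ of genus $g\geq3$. Cover $\M$ by open sets carrying holomorphic families of neck data $\mathsf d(s)$. For a tangent vector $v$ at $s$, the data $\mathsf d(s+\eps v)$ and $\mathsf d(s)^v$ have gauge equivalent connections over $\C[\eps]$. We put
\begin{equation}\label{gamma}
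\gamma(v)=\kappa^{-1}\ell_v+\frac{d}{d\eps}\,U\big(\mathsf d(s+\eps v),\mathsf d(s)^v\big).
\end{equation}
The data for this cylinder can be chosen linear in $\eps v$ and holomorphic in $s$, so $\gamma$ is a holomorphic $1$-form.

\begin{thm}\label{thm-connection}
The observables $O^{\mathsf d(s)}$, the forms $\gamma$ and the transition functions $U$ constitute a Fedosov model. The Feynman state of every handlebody is a state in the sense of Definition \ref{defn-state}. Every diffeomorphism $\phi$ of $\Sigma$ has a lift $\hat\phi$ such that $\hat\phi\Psi_Y\doteq\Psi_{\phi Y}$ for all handlebodies $Y$.
\end{thm}
\begin{proof}
Let $\mathsf d'(s)$ be a second family, and let $u(s)=U(\mathsf d'(s),\mathsf d(s))$. By \eqref{cocycle},
\[
u(s+\eps v)=U\big(\mathsf d'(s+\eps v),\mathsf d'^{\,v}\big)\;U(\mathsf d'^{\,v},\mathsf d^v)\;U\big(\mathsf d(s+\eps v),\mathsf d^v\big)^{-1}.
\]
Differentiating, and using \eqref{leg-cylinder} and \eqref{gamma}, we find
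\begin{equation}\label{gauge}
du\,u^{-1}=\gamma'-u\gamma u^{-1}.
\end{equation}
This is the required transformation rule.

Next, $O^{\mathsf d(s+\eps v)}$ is the conjugate of $O^{\mathsf d^v}$ by the element $U$ in \eqref{gamma}. With \eqref{leg-cylinder} this gives \eqref{flat}. If $v$ is tangent to $\cL_Y$, then $\Psi_Y^{\mathsf d(s+\eps v)}=U\Psi_Y^v$ by \eqref{cocycle}, and Lemma \ref{lem-leg} gives condition (2) of Definition \ref{defn-state}. Condition (1) and equation \eqref{symbol} are contained in Corollary \ref{cor-observables}. Left handlebodies are treated by reversing $t$.

A diffeomorphism $\phi$ transports our families to families of neck data for another metric on $\Sigma$. Fix one metric on the cylinder that interpolates between the two. The resulting elements $U$ intertwine the transition functions and the observables. They intertwine the forms $\gamma$ as well, because the proof of \eqref{gauge} applies to them. They carry the transported state of $Y$ to the Feynman state of $\phi Y$ for some metric that does not depend on $\rho$. This defines $\hat\phi$, and $\hat\phi\Psi_Y\doteq\Psi_{\phi Y}$ by Proposition \ref{prop-invariance}.

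It remains to prove Fedosov's equation. By \eqref{flat} the curvature $d\gamma-\frac12[\gamma,\gamma]$ commutes with every $O_a$, so it is a scalar. By \eqref{gauge} it is a globally defined holomorphic $2$-form, and it is closed by the Bianchi identity. It is invariant under every $\phi$, by the existence of $\hat\phi$. Lemma \ref{lem-2form}, applied to each power of $\hbar$, gives \eqref{fedosov}.
\end{proof}

\subsection{Localization}
Suppose that the circle acts on a closed three-manifold $M$ without fixed points. Let $S$ be the quotient orbifold, and write $TM=\R\oplus\pi^*TS$. Let $\nabla^0$ be the sum of the trivial connection and the pull-back of the Levi-Civita connection of $S$.

\begin{thm}\label{thm-seifert}
For every non-degenerate $\rho$ on $M$ we have $Z(M,\rho)=e^{-\beta\cs(\nabla^0)}$.
\end{thm}
\begin{proof}
The class of an orbit is central in $\pi_1M$, so its holonomy is $\pm1$. Hence parallel transport lifts the action to $\g_\rho$. In this proof, basic refers to the diagonal action of the circle.

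The angular form of $\nabla^0$ is basic. Using an equivariant collar, we can make the form $P_0$ of Lemma \ref{lem-extend} basic too. Then $dP_0$ is a smooth basic $3$-form on $M\times M$. The action on $M\times M$ is locally free and $H^\bullet(M\times M)=0$. By the Gysin sequence the basic cohomology is $2$-periodic, so it vanishes. Thus $dP_0$ has a basic primitive, and there is a basic propagator. With this propagator the integrand of every nonempty graph is a basic form of top degree, so it is zero. Hence $\Psi_M=1$.
\end{proof}

Let $M=\Sigma(m_1,m_2,m_3)$ be a Brieskorn homology sphere, oriented as the link of the singularity, and put $m=m_1m_2m_3$. Every irreducible connection on $M$ is non-degenerate \cite{FS}. The disc orbibundle bounded by $M$ has signature $-1$, and $\int p_1=-1/m$ for the natural extension of $\nabla^0$. Adding the signature defects of its three cone points gives the number
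\[
\cs(\nabla^0)=\varphi:=3-\frac1m+12\sum_js(m/m_j,m_j),
\]
where $s$ is the Dedekind sum; compare \cite{BW}. For the Poincar\'e sphere $\varphi=181/30$.

The $SU(2)$ Reshetikhin-Turaev invariant of $M$ at level $r-2$, in the canonical framing and with $Z_r(S^2\times S^1)=1$, is known \cite{LR,Hikami} to have the form
\begin{equation}\label{LR}
Z_r(M)=e^{-\pi i\varphi/2r}\Big(\sum_{\rho\ \mathrm{irreducible}}C_\rho\,e^{2\pi irCS(\rho)}+T_r\Big).
\end{equation}
Here the $C_\rho$ do not depend on $r$, and $T_r$ has an asymptotic expansion in $r^{-3/2}\C[[1/r]]$. The framing anomaly of $Z_r$ is $e^{-2\pi i(3-6/r)/24}$ per unit of $\cs$. Its $r$-dependent part is $e^\beta$ when $\beta=\pi i/2r$, and this fixes $\hbar$ in terms of $r$. By Remark \ref{rmk-anomaly}, $\hbar$ is then proportional to $1/r$. Comparing \eqref{LR} with Theorem \ref{thm-seifert}, we obtain the following.

\begin{cor}\label{cor-brieskorn}
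For a Brieskorn sphere $M$, the contribution of each irreducible flat connection $\rho$ to $Z_r(M)$ is $C_\rho\,e^{2\pi irCS(\rho)}Z(M,\rho)$, to all orders in $1/r$.
\end{cor}

\subsection{Proof of Theorem \ref{main-thm}}
Existence is Theorem \ref{thm-connection}. By Proposition \ref{prop-unique}, we may compute $Z^{\Sk}$ in the model of that theorem, using the Feynman states.

A twist $t_c$ extends over $Y_c$, so $\hat t_c\Psi_{Y_c}\doteq\Psi_{Y_c}$. Lifts are unique up to a constant, so $\tilde t_c\doteq\hat t_c$. It follows that $\tilde w\Psi_Y\doteq\Psi_{\phi Y}$. By Theorem \ref{thm-gluing},
\[
\langle\Psi'_X,\tilde w\Psi_Y\rangle_\rho\doteq\Psi_{X\cup\phi Y}\doteq Z(M_w,\rho).
\]
The same holds for $(w_0,\rho_0)$, and $Z(M_{w_0},\rho_0)\doteq1$ by Theorem \ref{thm-seifert}. Hence $Z^{\Sk}(w,\rho)\doteq Z(M_w,\rho)$. Every constant hidden in $\doteq$ comes from Pontryagin integrals and signatures, and none depends on $\rho$. \qed

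\appendix

\section{Feynman diagrams}\label{app-feynman}
We recall the Feynman rules and the variation formula. The arguments are those of \cite{AS,Kontsevich,BT,BC}, with loops included as in \cite{CS}.

A graph $\Gamma$ has trivalent \emph{bulk vertices} and univalent \emph{Wilson vertices}. The latter are cyclically ordered on the components of the link $K$. Each half-edge is either part of an edge or a free \emph{leg}. Loops are allowed, and $\Gamma$ may be disconnected or empty. We let $C_\Gamma$ be the compactified space of positions of the vertices. Its dimension is the number of half-edges.

The form $w_\Gamma$ is obtained as follows. Put $P$ on each edge with distinct endpoints, $\xi$ on each loop and $\eta(y)$ on each leg. Contract with $\tr(x[y,z])$ at each bulk vertex. On each component of $K$, let the Wilson vertices act on $\C^2$, separate them by parallel transport, and take the trace. The result does not depend on the orientation of $K$, because $\C^2$ is self-dual. All signs are those of Wick's theorem for the BV action
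\[
\int\tfrac12\tr(a\,d_\rho a)+\tfrac\kappa6\tr(a\,[a,a])
\]
and the observable $\tr\mathrm{Hol}_K(\rho+\kappa a)$, with $\varpi$ oriented so that $P$ is the covariance of $a$.

The twist $\tw(K)$ is the integral over $K$ of the connection form that $\nabla$ induces on the normal bundle, written in the framing of $K$. We normalize it so that its variation in a family is the integral of the Euler form.

\begin{lem}\label{lem-stokes}
There are universal series $\alpha,\beta\in\hbar\,\C[[\hbar]]$ with the following property. Suppose that $\nabla,K,P,\eta$ vary over $[0,1]$, with $P$ and $\eta$ closed on the total space and with compactly supported integrands. Then \eqref{state} is multiplied by $\exp(\beta\int p_1)$.
\end{lem}
\begin{proof}
By Stokes' theorem the variation of the graph sum is a sum over the faces on which a set $T$ of vertices collides. On such a face, write each edge between distinct vertices of $T$ as $\varpi\,\Omega+\xi$ and expand. Only the $\varpi$-edges depend on the infinitesimal configuration of $T$, over which we integrate first.

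Suppose that $T$ has two vertices, and that either one of them is a bulk vertex and there is exactly one $\varpi$-edge, or both are Wilson vertices and there is none. The integral is then $\pm1$, and the result is the amplitude of the contracted graph. These terms cancel by the Jacobi identity and by the relation $[x,y]=xy-yx$ on $\C^2$.

In all other cases the integral vanishes unless every half-edge at $T$ belongs to a $\varpi$-edge. For $|T|=2$ this holds by degree, or because $\varpi$ is odd. For $|T|\geq3$, a vertex with no $\varpi$-edge can be moved without changing the integrand. The same is true, radially, of a bulk vertex whose $\varpi$-edges all go to a single neighbor. For a bulk vertex $z$ with exactly two $\varpi$-edges, going to $x\neq x'$, the involution $z\mapsto x+x'-z$ changes the sign of the integral.

So $T$ is a union of components of $\Gamma$ without legs. If there were several, one of them could be translated, so $T$ is a single component. Its weight is a scalar, by Schur's lemma in the case that it meets the link. For a component in the bulk, the fiber integral is a universal $4$-form in $\nabla$, so it is a multiple of $p_1$. The sum of these multiples defines $\beta$. For components on the link, the sum of the fiber integrals is the pull-back, by the unit tangent of $K$, of a universal $2$-form on the sphere bundle. This form is closed, by the same cancellations applied to the infinitesimal configurations. So it is a multiple of $\varpi$, and its pull-back is a multiple $\alpha$ of the Euler form of the normal bundle.

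The graph sum is therefore multiplied by $\exp(\beta\int p_1)$ and by the exponential of $\alpha$ times the change in $\tw(K)$. The second factor is removed in \eqref{state}.
\end{proof}

\section{Configuration spaces}\label{app-config}
Let $C_n(X)$ be the compactified space of $n$ distinct points in $X$ \cite{AS}. It is a manifold with corners, with one boundary defining function $r_T$ for each set $T$ of at least two points. On $C_2(X)$ we write $r$ for this function.

\begin{defn}
A form on $C_2(X)$ is \emph{admissible} if it is smooth in the interior and, in a collar of the boundary, equals $\theta_0+\theta_1+dr\wedge\theta_2$ with the following properties. The form $\theta_0$ is pulled back from the boundary, and we call it the boundary value. The forms $\theta_1,\theta_2$ do not contain $dr$. We have $\theta_1=O(r^{1/2})$ and $\theta_2=O(r^{-1/2})$, and these bounds persist when any number of vector fields tangent to the boundary are applied.
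\end{defn}

\begin{lem}\label{lem-admissible}
\leavevmode
\begin{enumerate}
\item Products of pull-backs of admissible forms to $C_n(X)$, or to $C_\Gamma$, are locally integrable and satisfy Stokes' theorem.
\item Let $\cR$ be the complex of admissible forms whose boundary value is pulled back from $X$. It computes the cohomology of $X\times X$, with or without compact supports.
\item If $P$ is a smooth propagator, then $P*P$ lies in $\cR$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The pull-back of $r$ by the pair $i,j$ is, up to a positive smooth factor, the product of the $r_T$ with $i,j\in T$. So $r^{-1/2}dr$ pulls back to a combination, with bounded coefficients, of smooth forms and the forms $r_T^{-1/2}dr_T$. Each $dr_T$ occurs at most once in a product, which gives integrability. Apply Stokes' theorem to the region where all $r_T\geq\delta$, and let $\delta\to0$. The boundary integrals converge by dominated convergence.

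(2) Integration in $r$ preserves the bounds and gives a homotopy from an admissible form to its boundary value. So $\cR$ satisfies the Poincar\'e lemma at the points of the diagonal. It also admits partitions of unity on $X\times X$. It is therefore a fine resolution of the local system.

(3) The form $P*P$ is a fiber integral along $C_3(X)\to C_2(X)$. This map is a smooth fibration except at the corner of the faces $\{1,2\}$ and $\{1,2,3\}$, where it has the local form $r=r_{12}\,r_{123}$. Integrate a smooth form over the hyperbola on which this product is fixed. The result is the integral over the two axes, plus an error $O(r\log r)$, plus a term $O(\log r)\,dr$. The same estimates hold for tangential derivatives. So $P*P$ is admissible.

Its boundary value has two parts. In the first, the middle vertex stays away from the two endpoints, and this part is pulled back from $X$. In the second, all three points collide, and we integrate $\varpi\wedge\varpi$ over the position of the middle vertex. This integral vanishes by the involution used in Lemma \ref{lem-stokes}. The terms containing $\xi$ vanish by degree.
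\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} S. Axelrod and I. M. Singer, \emph{Chern-Simons perturbation theory II}, J. Differential Geom. 39 (1994).
\bibitem{BW} C. Beasley and E. Witten, \emph{Non-abelian localization for Chern-Simons theory}, J. Differential Geom. 70 (2005).
\bibitem{BC} R. Bott and A. S. Cattaneo, \emph{Integral invariants of 3-manifolds I, II}, J. Differential Geom. 48 (1998) and 53 (1999).
\bibitem{BT} R. Bott and C. Taubes, \emph{On the self-linking of knots}, J. Math. Phys. 35 (1994).
\bibitem{BFK} D. Bullock, C. Frohman and J. Kania-Bartoszy\'nska, \emph{Understanding the Kauffman bracket skein module}, J. Knot Theory Ramifications 8 (1999).
\bibitem{CMR} A. S. Cattaneo, P. Mnev and N. Reshetikhin, \emph{Perturbative quantum gauge theories on manifolds with boundary}, Comm. Math. Phys. 357 (2018).
\bibitem{CS} A. S. Cattaneo and T. Shimizu, \emph{A note on the $\Theta$-invariant of 3-manifolds}, Quantum Topol. 12 (2021).
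\bibitem{CFG} K. Costello, J. Francis and O. Gwilliam, \emph{Chern-Simons factorization algebras and knot polynomials}, arXiv:2602.12412.
\bibitem{DU} G. Daskalopoulos and K. Uhlenbeck, \emph{An application of transversality to the topology of the moduli space of stable bundles}, Topology 34 (1995).
\bibitem{DGLZ} T. Dimofte, S. Gukov, J. Lenells and D. Zagier, \emph{Exact results for perturbative Chern-Simons theory with complex gauge group}, Commun. Number Theory Phys. 3 (2009).
\bibitem{Fedosov} B. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994).
\bibitem{FS} R. Fintushel and R. Stern, \emph{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. 61 (1990).
\bibitem{Goldman} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).
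\bibitem{GX} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $SU(2)$-character varieties}, in Geometry, Rigidity, and Group Actions, Univ. Chicago Press, 2011.
\bibitem{GLL} R. Grady, Q. Li and S. Li, \emph{Batalin-Vilkovisky quantization and the algebraic index}, Adv. Math. 317 (2017).
\bibitem{GS} S. Gunningham and P. Safronov, \emph{Deformation quantization and perverse sheaves}, preprint.
\bibitem{Hikami} K. Hikami, \emph{On the quantum invariant for the Brieskorn homology spheres}, Internat. J. Math. 16 (2005).
\bibitem{Hitchin} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{KW} A. Khoroshkin and T. Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.
\bibitem{KS} T. Kitano and T. Shimizu, \emph{Gluing formula for an invariant related to the Chern-Simons perturbation theory}, preprint.
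\bibitem{Kontsevich} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol. II, Birkh\"auser, 1994.
\bibit```
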